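# Compressing capped gropes: a finitely presented good group that is not subexponentially amenable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a finitely presented group that is good in the sense of Freedman and Quinn but is not subexponentially amenable. Topological surgery and the $s$-cobordism theorem therefore hold for new closed 4-manifolds. We also prove that the topological full group of every minimal Cantor system is good. The main tool is a compression theorem: a capped grope can be replaced by gropes of height $H$ whose double point loops move a given point of a Hilbert space by only $O(H^{1-c})$.

## 1. Introduction

A group $\Gamma$ is *good* if, for every disc-like capped grope of height $3/2$ and every homomorphism from its fundamental group to $\Gamma$, the framed attaching circle bounds an immersed disc in the grope whose double point loops map to $1$. For good fundamental groups the disc embedding theorem holds, and with it 4-dimensional topological surgery and the 5-dimensional $s$-cobordism theorem [FQ, BKKPR].

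### Previous results

Freedman proved that elementary amenable groups are good [F1, F2]. Freedman–Teichner [FT1] and Krushkal–Quinn [KQ] proved that groups of subexponential growth are good. Goodness passes to subgroups, quotients, extensions and direct limits [FT1, BKKPR]. The closure of the groups of subexponential growth under these operations is the class $\mathcal{SG}$ of *subexponentially amenable* groups.

For arbitrary groups, surgery works for special kernels, such as $\pi_1$-null kernels in the $\omega$-term of Dwyer's filtration [FT2, K2]. A recent preprint of OpenAI [O1] shows that groups containing a nonabelian free group are not good. We do not use that result.

Krushkal [K3] recently found the first good groups outside $\mathcal{SG}$. They come from topological full groups of minimal subshifts containing arbitrarily high powers of words, such as Sturmian shifts with unbounded continued fraction coefficients. These groups are not finitely presented, so they are not fundamental groups of compact manifolds. He raises the question of producing finitely presented good groups outside $\mathcal{SG}$.

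### New results

Let $\lambda=(\sqrt5-1)/2$. Let $G$ be the group of right-continuous interval exchanges of $[0,1)$ with breakpoints and translations in $\mathbb Z[\lambda]$, extended by the identity outside $[0,1)$. Let $E$ be the group of bijections of $[0,\infty)$ generated by $G$ and $x\mapsto\lambda x$.

**Theorem A.** *The group $E$ is finitely presented and good, and $E\notin\mathcal{SG}$.*

In particular, there are closed 4-manifolds with fundamental group $E$, and the surgery and $s$-cobordism theorems hold for all of them.

For a minimal homeomorphism $\varphi$ of a Cantor set, the *topological full group* $[[\varphi]]$ consists of the homeomorphisms that agree locally with powers of $\varphi$. These groups are amenable [JM].

**Theorem B.** *The topological full group of every minimal Cantor system is good.*

The group $G$ is the full group of the Sturmian shift of slope $\lambda=[0;1,1,\dots]$, which the result of [K3] does not cover. Its self-similarity is what makes $E$ finitely presented.

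Both theorems rest on a general criterion. Let $\Gamma$ have a finite symmetric generating set $S\ni1$, with word length $|g|$. A *Hilbert length* is a function $\|g\|=\|gx-x\|$, where $\Gamma$ acts by affine isometries on a real Hilbert space and $x$ is a point with $\|sx-x\|\le1$ for all $s\in S$. Throughout, $c=10^{-6}$.

**Theorem C.** *Suppose that for arbitrarily large $n>0$ there are a Hilbert length $\|\cdot\|_n$ and a good subgroup $\Lambda_n\le\Gamma$ such that*
$$\{g:\ |g|\le n^3,\ \|g\|_n\le n\}$$
*meets at most $\exp(n^{1+c})$ cosets $g\Lambda_n$. Then $\Gamma$ is good.*

**Corollary D.** *The group $\Gamma$ is good in each of the following cases.*

1. *The random walk with steps uniform on $S$ has return probability $p_{2t}\ge\exp(-t^{1/3+10^{-7}})$ for infinitely many $t$.*
2. *Some Hilbert length satisfies $\|g\|\ge a|g|^\alpha-b$, with $a>0$ and $\alpha>1/(1+c)$.*
3. *$\Gamma$ acts on a set $X$, and $A\subset X$ has good setwise stabilizer. The set $\partial=\bigcup_{s\in S}(sA\triangle A)$ is finite, and $|S^r\partial|=O(r^d)$ for some $d<1+c$.*

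Case 2 includes every finitely generated amenable group of finite Assouad–Nagata dimension. Such a group has Hilbert compression exponent 1 [Ga], and amenability makes the embeddings equivariant [CTV]. We do not decide whether all amenable groups are good.

### Method

The pigeonhole arguments of [KQ, K2, K3] compare the $2^H$ caps on a branch of a split grope with the number of group elements, or cosets, that they carry. Existing height raising bounds the lengths of these elements linearly in $H$.

We obtain a sublinear bound for Hilbert lengths. Height raising produces a Lipschitz map from a tree to Hilbert space. By the convexity argument of Bourgain [B], in the Markov chain form of Lee–Naor–Peres [LNP], many of its branches must stay close together. We keep those branches, move the base point next to them, and iterate.

## 2. Labelled gropes

A *capped grope* is defined recursively. It is either a disc, called a *cap*, or a compact oriented surface of positive genus with one boundary circle, called the *base*, with a capped grope attached to each curve of a standard symplectic basis. It has *height* $h$ if every cap lies above exactly $h$ surfaces. We also allow gropes of nonuniform height. We use the untwisted 4-dimensional thickening, which is contractible.

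A *system* consists of:

- finitely many capped gropes, its *members*, with finitely many plumbings and self-plumbings of their caps;
- a principal $\Gamma$-cover of the resulting 4-manifold;
- a lift $\widetilde K$ of each immersed member $K$ to this cover.

Framed capped gropes found inside a system, with only cap–cap intersections, are regarded as a new system by taking a regular neighbourhood. Covers and lifts are inherited unless we say otherwise.

Order the two sheets at a double point, and suppose they lie in $K$ and $K'$. The *label* from $K$ to $K'$ is the element $g$ such that the first sheet in $\widetilde K$ meets the second sheet in $g\widetilde K'$. The opposite order gives $g^{-1}$. Label sets $T$ will be symmetric and contain $1$. Replacing the lifts by $a^{-1}\widetilde K$ and $a'^{-1}\widetilde K'$ changes the label by
$$g\longmapsto a^{-1}ga'. \tag{2.1}$$

A system is *solvable* if its framed attaching circles bound pairwise disjoint immersed discs whose double point loops have trivial holonomy. This does not depend on the lifts. Goodness of $\Gamma$ says that every one-member system of height $3/2$ is solvable. A system *reduces* to a finite collection of systems if their solvability implies its solvability.

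We use the framed operations of [FQ, Chapter 2], together with grope splitting [K1, KQ, K2].

**Contraction.** Contracting the top stage lowers the height by one and creates no new labels.

**Splitting.** The only *branch* of a cap is a single leaf. A branch of any other capped grope is obtained by choosing a dual pair in the base, choosing a branch of each of the two attached gropes, and joining these two *halves* to a new root. So a branch is a rooted binary tree whose leaves are caps.

One can cut a cap or an upper surface along a separating arc by tubing the surface below and doubling the dual grope. Working from the top down, one makes every surface above the base have genus one [K2, §1]. Each new branch is a copy of an old branch, with caps replaced by parallel copies of caps or of their pieces.

We then cut each base into a planar surface and genus-one pieces, and regard these pieces as the bases of separate members. This is a reduction, because disjoint solutions for the pieces glue to the planar surfaces. Each resulting member has just one branch, and is called *dyadic*. Each double point is a parallel copy of an old one, with the same label.

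**Pruning.** Let $Y$ be a set of leaves of a rooted binary tree. Say that $Y$ has *rank at least $0$* if it is nonempty. For $r\ge1$, it has *rank at least $r$* if its part in one half has rank at least $r$, or its parts in both halves have rank at least $r-1$.

**Lemma 1.**

(a) *If a set $Y$ of caps of a dyadic member has rank at least $r$, the member can be replaced by one of height $r$ with the same attaching circle. Every sheet of the new member at a double point is parallel to such a sheet in a cap of $Y$, with the same label.*

(b) *In the complete binary tree of height $N$, every set of more than $\sum_{i<r}\binom Ni$ leaves has rank at least $r$. In particular, if $N$ is even, a set containing at least half the leaves has rank at least $N/2$.*

*Proof.* (a) Induct on the tree; a single cap needs no change. If both halves have rank at least $r-1\ge0$, keep the base and treat both halves. Otherwise one half has rank at least $r$. Replace that half by a grope of height $r$, discard the other half, and surger the base using two parallel copies of the new grope. All this takes place in the thickening before plumbing, so labels are preserved.

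(b) If $Y$ fails to have rank at least $r$, then both halves fail to have rank at least $r$, and one fails to have rank at least $r-1$. Induction and Pascal's identity give $|Y|\le\sum_{i<r}\binom Ni$. ∎

**Lemma 2 (separation).** *Divide the members of a system with labels in $T$ into families $\mathcal A$ and $\mathcal B$. Suppose each member of $\mathcal B$ has a uniform positive height. The two families can be made disjoint, keeping all attaching circles, so that:*

- *the members of $\mathcal A$ keep their bodies and have labels in $T^2$;*
- *the members of $\mathcal B$ lose one stage, and no new labels appear between them.*

*Proof.* Contract the top stages of $\mathcal B$, and push the caps of $\mathcal A$ off the contractions [FQ, §2.3]. New double points of $\mathcal A$ arise from pairs of sheets that met dual caps of a member of $\mathcal B$. Their labels are products of two old labels, one leading into that member and one leading out. The double points within $\mathcal B$ are parallel copies of old ones. ∎

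The next lemma is a version of the pigeonhole arguments of [KQ, K2, K3].

**Lemma 3.** *Let $\Lambda\le\Gamma$ be good. Suppose a system has height $H\ge3$ and its labels meet at most $N$ cosets $g\Lambda$. If $(N+1)(H+1)^2\le2^H$, the system is solvable.*

*Proof.* At each double point, colour one sheet red. Colour the other sheet by the coset $g\Lambda$, where $g$ is the label from it to the red sheet. Split the caps so that each carries sheets of at most one colour, and split into dyadic members. Call caps without double points red.

Each member has $2^H$ caps, so some colour occurs on at least $(H+1)^2>\sum_{i<3}\binom Hi$ of them. By Lemma 1, we may make every member monochromatic and of height 3.

Every remaining double point joins a red member to a member coloured by a coset. If $K$ has colour $a\Lambda$, replace $\widetilde K$ by $a^{-1}\widetilde K$. By (2.1), all labels now lie in $\Lambda$.

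Apply Lemma 2 repeatedly, taking $\mathcal B$ to be one member at a time and $\mathcal A$ to be the members not yet treated. We obtain pairwise disjoint members of height 2, still with labels in $\Lambda$. The fundamental group of each is generated by its double point loops, so its holonomy lies in $\Lambda$. Contract each to height $3/2$ and use the goodness of $\Lambda$. ∎

## 3. Trees inside a grope

Fix $h\ge1$ and a label set $T$. Consider rooted binary trees whose leaves carry elements of $\Gamma$, called *positions*. A *$(0,g)$-tree* is any such tree with all positions equal to $g$. For $m\ge1$, an *$(m,g)$-tree* has the following two halves:

- the first is an $(m-1,g)$-tree;
- the second is a complete binary tree of height $h$ in which each leaf is replaced by an $(m-1,g')$-tree, for some $g'\in gT^2$ depending on the leaf.

Following first halves shows that every $(m,g)$-tree has a leaf with position $g$.

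**Lemma 4.** *A system of height $h+2m$ with labels in $T$ contains a system with the same attaching circles whose caps $C$ can be given positions $p(C)$ so that:*

1. *every label from a cap $C$ to a cap $C'$ lies in $p(C)\,T\,p(C')^{-1}$;*
2. *every branch is an $(m,1)$-tree.*

*Proof.* For $m=0$, take $p=1$.

Let $m\ge1$. Index the dual pairs of all the bases by $i$, and let $A_i,B_i$ be the gropes attached to the $i$-th pair. They form a system of height $h+2m-1$. Lower the $A_i$ to height $h$ and apply Lemma 2. The two families are now disjoint. The $A_i$ have labels in $T^2$. The $B_i$ have height $h+2(m-1)$ and labels in $T$.

By induction, replace the $B_i$, inside their neighbourhood, by gropes $B_i^*$ with a position function $p_0$. By a small finger move, give each cap of each $A_i$ a pair of self-intersections with label $1$.

Now perform the standard height-raising step [FQ, §2.7]. Two parallel copies of $B_j^*$, joined by an annulus in the normal circle bundle of the base below, form a framed sphere-like capped grope transverse to $A_j$. It meets the base of $A_j$ once. Its only other intersections are cap intersections parallel to those of $B_j^*$.

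At each double point of the $A$-family, choose one sheet. Suppose it lies in $A_i$, the other sheet lies in $A_j$, and the label is $g\in T^2$. Push the chosen sheet down to the base of $A_j$. Tube each resulting intersection into a new parallel copy of the transverse grope. In the lift of $A_i$, the copies of $B_j^*$ so attached run parallel to $g\widetilde B_j^*$.

Every cap of the $A$-family has become an embedded surface of positive genus. Each of its dual pairs, with everything above it, is a parallel copy of a dual pair in the base of some $B_j^*$. Since the two families were disjoint, all remaining intersections are between caps. The original bases, the enlarged $A_i$ and the $B_i^*$ form the required system.

Each cap $C$ of this system is a cap $C_0$ of some $B_j^*$, or a parallel copy of one. Its lift runs along $g\widetilde C_0$, with $g=1$ in the first case and $g$ as above in the second. Put $p(C)=g\,p_0(C_0)$. A label $\ell$ from $C_0$ to $C_0'$ gives the label $g\ell g'^{-1}$ from $C$ to $C'$. This proves (1).

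A branch through the $i$-th dual pair has a branch of $B_i^*$ as its first half. Its second half passes through the $h$ stages of $A_i$. At each of the $2^h$ former caps it continues as a branch of some $B_j^*$, with all positions multiplied on the left by one element of $T^2$. This proves (2). ∎

## 4. Compression

Fix the absolute constants
$$J=2^{18},\qquad m=2^{J+9},\qquad H_0=4(m+J).$$

**Lemma 5.** *Let $F$ map the vertices of a regular rooted tree of depth $m$ to a Hilbert space, sending adjacent vertices to points at distance at most $\rho$. Then there are $n=2^k$ with $9\le k\le J+8$, a vertex $u$, and an $n$-th generation descendant $v_0$ of $u$, such that*
$$\|F(v)-F(v_0)\|\le n\rho/128$$
*for at least half of the $n$-th generation descendants $v$ of $u$.*

*Proof.* Let $Z_0,\dots,Z_m$ be the image of a uniformly random path from the root to a leaf. For $n=2^k\le m$, let $e_k$ be the average of
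$$n^{-2}\,\mathbb E\|Z_{t+n}-Z_t\|^2$$
over $t=0,n,2n,\dots,m-n$. Then $0\le e_k\le\rho^2$. So some $k\in[9,J+8]$ satisfies $e_k-e_{k+1}\le\rho^2/J$.

For $t$ a multiple of $2n$, put $a=Z_{t+n}-Z_t$ and $a'=Z_{t+2n}-Z_{t+n}$. By the parallelogram law, $e_k-e_{k+1}$ is the average of $\mathbb E\|a'-a\|^2/(4n^2)$ over these $t$. Hence for some $t$ and some vertex $u$ of depth $t+n$,
$$\mathbb E\big(\|a'-a\|^2\ \big|\ \text{the path visits }u\big)\le4n^2\rho^2/J.$$

The vertex $u$ determines both $a$ and $Z_{t+n}$. So the variance of $F(v)$, over the $n$-th generation descendants of $u$, is at most $4n^2\rho^2/J$. For some such descendant $v_0$, the mean of $\|F(v)-F(v_0)\|^2$ is at most twice this variance. By Markov's inequality, at least half of the $F(v)$ lie within $4n\rho/\sqrt J=n\rho/128$ of $F(v_0)$. ∎

Fix a Hilbert length $\|g\|=\|gx-x\|$, and write
$$T(L,D)=\{g:\ |g|\le L,\ \|g\|\le D\}.$$
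These sets are symmetric, and $T(L,D)\,T(L',D')\subset T(L+L',D+D')$.

**Proposition 6.** *A system of height $H\ge H_0$ with labels in $T(L,D)$ reduces to finitely many systems, each having height $qH$ and labels in $T(q^2L,\,q^{1-c}D)$ for some integer $q\in[2^7,2^{J+6}]$.*

*Proof.* Apply Lemma 4 with $h=H-2m$ and $T=T(L,D)$, and split into dyadic members. Copies of caps inherit their positions. Each member is then an $(m,1)$-tree, and Lemma 4(1) still holds.

*Choosing caps.* Fix a member $K$. The recursive definition of an $(m,1)$-tree gives a $2^h$-ary tree of depth $m$. A vertex $v$ of depth $j$ is an $(m-j,g_v)$-tree, and its children are the $2^h$ trees inserted in its second half. Adjacent vertices satisfy $g_v^{-1}g_{v'}\in T^2$.

Apply Lemma 5 to $F(v)=g_vx$, with $\rho=2D$. We obtain $n$, $u$, $v_0$, and a set $Y$ containing at least half of the $2^{nh}$ descendants of $u$ in generation $n$, such that
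$$g_{v_0}^{-1}g_v\in T(4nL,\ nD/64)\qquad(v\in Y). \tag{4.1}$$
Call $n$ the *scale* of $K$.

For each $v\in Y$, choose a cap with position $g_v$ in the subtree $v$. Once the intervening first halves are ignored, the $2^{nh}$ descendants are arranged as the leaves of a complete binary tree of height $nh$. By Lemma 1(b), the chosen caps have rank at least $nh/2$. Prune $K$ to height $nh/2$ using these caps, and replace its lift by $g_{v_0}^{-1}\widetilde K$.

Do this for every member. By (2.1), (4.1) and Lemma 4(1), every label between members of scale at most $n$ lies in
$$T\big((8n+1)L,\ (n/32+1)D\big).$$

*Separating scales.* There are at most $J$ scales. Apply Lemma 2 with $\mathcal A$ the members of largest scale and $\mathcal B$ all the others. Set $\mathcal A$ aside and repeat with $\mathcal B$, which has acquired no new labels.

At the end, the members of each scale $n$ form a separate system. Its labels lie in
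$$T\big((16n+2)L,\ (n/16+2)D\big).$$
Its height is at least $n(H-2m)/2-J$, which is at least $nH/4$ because $H\ge H_0$.

Put $q=n/4$ and lower the height to $qH$. Since $2^7\le q\le2^{J+6}$ and $c(J+6)<1$,
$$16n+2=64q+2\le q^2,\qquad n/16+2=q/4+2\le q/2\le q^{1-c}.\qquad∎$$

**Theorem 7 (compression).** *For every one-member system of height $3/2$ there is a constant $M$ with the following property. For every Hilbert length and every integer $H\ge1$, the system reduces to finitely many systems of height $H$ with labels in $T(MH^2,\,MH^{1-c})$.*

*Proof.* Raise the height to $H_0$ [FQ, §2.7]. Let $L_0\ge1$ bound the word lengths of the resulting labels. They lie in $T(L_0,L_0)$ for every Hilbert length.

Apply Proposition 6 repeatedly. Each system obtained has height $QH_0$ and labels in $T(Q^2L_0,Q^{1-c}L_0)$, where $Q$ is the product of the factors $q$ used to reach it. Stop treating a system as soon as $Q\ge H$. Then $Q\le2^{J+6}H$. Lower its height to $H$, and take $M=2^{2J+12}L_0$. ∎

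**Proof of Theorem C.** Take a one-member system of height $3/2$, with constant $M$ as in Theorem 7. Choose a large $n$ as in the hypothesis, and put $H=\lfloor(n/M)^{1/(1-c)}\rfloor$. Then $MH^{1-c}\le n$ and $MH^2\le n^3$.

Apply Theorem 7 to $\|\cdot\|_n$. The labels of each resulting system meet at most $\exp(n^{1+c})$ cosets of $\Lambda_n$. Since $1/(1-c)>1+c$, for large $n$ we have
$$(\exp(n^{1+c})+1)(H+1)^2\le2^H.$$
Each of these systems is solvable by Lemma 3. ∎

## 5. Proofs of Corollary D and Theorem B

**Case 1.** Put $\gamma=1/3+10^{-7}$. Let $\nu$ be uniform on $S$, and let $a_j=\|\nu^{*j}\|_2^2=p_{2j}$. If $a_t\ge\exp(-t^\gamma)$, then some $j<t$ satisfies
$$a_{j+1}/a_j\ge\exp(-t^{\gamma-1})\ge1-t^{\gamma-1}.$$
For the unit vector $\xi=\nu^{*j}/\sqrt{a_j}$ and any $s\in S$,
$$\frac{\|s\xi-\xi\|_2^2}{|S|^2}\le\frac1{2|S|^2}\sum_{s_1,s_2\in S}\|s_1\xi-s_2\xi\|_2^2=1-\|\nu*\xi\|_2^2\le t^{\gamma-1}.$$
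So with $n=t^{(1-\gamma)/2}/|S|$, the function $\|g\|_n=n\|g\xi-\xi\|_2$ is a Hilbert length.

If $\|g\|_n\le n$, then $\langle g\xi,\xi\rangle\ge1/2$. All these inner products are nonnegative, and $\sum_g\langle g\xi,\xi\rangle=1/a_j\le\exp(t^\gamma)$. So there are at most $2\exp(t^\gamma)=\exp(O(n^{2\gamma/(1-\gamma)}))$ such $g$. Since $2\gamma/(1-\gamma)<1+c$, Theorem C applies with $\Lambda_n=1$.

**Case 2.** If $\|g\|\le n$, then $|g|=O(n^{1/\alpha})$. There are $\exp(O(n^{1/\alpha}))$ such elements, and $1/\alpha<1+c$.

**Case 3.** We may assume $\partial\ne\varnothing$, since otherwise $\Gamma$ is the stabilizer of $A$. Write $V(r)=|S^r\partial|$. For an integer $n\ge1$, define
$$f(y)=1_A(y)\,\min\{n,\operatorname{dist}(y,\partial)\},$$
with distance taken in the Schreier graph. For $s\in S$, the function $sf-f$ is bounded by $1$ and supported in $S^n\partial$. The action on the affine space $f+\ell^2(X)$ therefore gives a Hilbert length
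$$\|g\|_n=\|gf-f\|_2/\sqrt{V(n)}.$$

Also $\|f-n1_A\|_2\le n\sqrt{V(n)}$. If $\|g\|_n\le n$, the triangle inequality gives $n\|1_{gA}-1_A\|_2\le3n\sqrt{V(n)}$, so
$$|gA\triangle A|\le9V(n).$$
If also $|g|\le n^3$, then $gA\triangle A\subset S^{n^3}\partial$. The number of possible sets $gA$, and hence of cosets of the stabilizer, is at most
$$(V(n^3)+1)^{9V(n)}=\exp(O(n^d\log n)).$$
Theorem C applies. ∎

**Proof of Theorem B.** It suffices to treat a finitely generated subgroup $\Gamma\le[[\varphi]]$. Identify a $\varphi$-orbit with $\mathbb Z$, and let $A=\mathbb N$. Each generator moves all integers by a bounded amount. So $\partial$ is finite and $|S^r\partial|=O(r)$. The stabilizer of a half-orbit is locally finite [P; M, §§2–3], hence good. Corollary D(3) applies. ∎

## 6. Proof of Theorem A

Double each point of $\mathbb Z[\lambda]/\mathbb Z$ in the circle $\mathbb R/\mathbb Z$. Rotation by $\lambda$ becomes a minimal homeomorphism of a Cantor set, the Sturmian shift, and its topological full group is $G$. So $G$ is good by Theorem B. It is finitely generated [M, Corollary 5.5 and §6]. Its commutator subgroup is not in $\mathcal{SG}$ [GM, Proposition 2.4], so $E\notin\mathcal{SG}$.

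Write $t(x)=\lambda x$, $\theta(g)=tgt^{-1}$ and $I_j=[0,\lambda^j)$. Then $\theta^j(G)$ is the subgroup of $G$ supported in $I_j$.

The group $E$ is the ascending HNN extension of $G$ along $\theta$. Indeed, every element of that extension has the form $t^{-i}gt^j$. If it acts trivially, its slope gives $i=j$, and then $g=1$. So $E$ has the normal subgroup $\bigcup_i t^{-i}Gt^i$, an increasing union of good groups, with quotient $\mathbb Z$. Hence $E$ is good.

It remains to prove that $E$ is finitely presented. Using an ascending HNN extension for this purpose follows Grigorchuk [Gr]. We first present a central extension of $G$, and then use finite generation of $H_2(G)$; compare [O2].

Let $S$ now be a finite generating set of $G$ with $1\notin S$. Let $F$ be the free group on $S$, and write $\bar w\in G$ for the image of a word $w$. Choose an endomorphism $\Theta$ of $F$ lifting $\theta$. For $R\subset\ker(F\to G)$, put
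$$\widehat G=F/\langle\!\langle\,\Theta^j(R):j\ge0\,\rangle\!\rangle.$$
This group maps onto $G$, and $\Theta$ descends to it.

**Proposition 8.** *For a suitable finite set $R$, the kernel of $\widehat G\to G$ is central.*

### 6.1. Two measures of size

A *figure* is a finite union of intervals $[a,b)\subset[0,1)$ with endpoints in $\mathbb Z[\lambda]$. Figures of equal measure are related by a piecewise translation over $\mathbb Z[\lambda]$: slide each to an initial interval. Consequently, any such piecewise translation $U\to V$ between figures extends to an element of $G$ supported in $U\cup V$.

Let $\mu(g)$ be the measure of the support of $g$. Let $a\mapsto a^*$ be Galois conjugation, so $|\lambda^*|=1/\lambda$. Regard $g$ as a map of $\mathbb R$. Let $\kappa(g)$ be the maximum of $|a^*|$ as $a$ ranges over the discontinuities of $g$ and $g^{-1}$ and the values of $g(x)-x$. Then
$$\kappa(g^{-1})=\kappa(g),\quad \kappa(gh)\le\kappa(g)+\kappa(h),\quad \kappa(\theta g)=\kappa(g)/\lambda,\quad \mu(\theta g)=\lambda\mu(g).$$
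Subadditivity holds because a discontinuity of $gh$ is either one of $h$ or the $h$-preimage of one of $g$.

A nonzero $a\in\mathbb Z[\lambda]$ satisfies $|aa^*|\ge1$. This has two consequences.

- Only finitely many elements of $G$ have $\kappa$ below a given bound.
- Each component of the support of $g$ has length at least $1/(2\kappa(g))$. So there are at most $2\kappa(g)\mu(g)$ components.

Put $\sigma=\max_{s\in S}\kappa(s)$.

### 6.2. Generators with small support

The conjugates of $\theta(G)$ generate $G$. To see this, divide $[\lambda,1)$ into intervals $U_1,U_2$ of lengths $\lambda^3,\lambda^4$. Given $g$, choose $g_1$ supported in $U_1\cup gU_1$ and agreeing with $g$ on $U_1$. Choose $g_2$ in the same way for $g_1^{-1}g$ and $U_2$. Then $g_2^{-1}g_1^{-1}g\in\theta(G)$. Each $g_i$ is conjugate into $\theta(G)$, since $\mu(g_i)\le2\lambda^3<\lambda$.

Put into $R$ relations expressing each $s\in S$ as a product of elements $u\,\Theta(s')^{\pm1}u^{-1}$ with $s'\in S$. Let $\mathcal U$ be the finite set of words $u$ used, and let $\ell_0$ bound their lengths. Define
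$$X_0=S,\qquad X_{j+1}=\{u\,\Theta(x)\,u^{-1}:u\in\mathcal U,\ x\in X_j\}.$$
By induction, each $X_j$ generates $\widehat G$.

Let $b_0=\sigma$ and $b_{j+1}=b_j/\lambda+2\sigma\ell_0$. With $B=1+\sigma(1+4\ell_0)$, we have
$$0<\mu(\bar x)\le\lambda^j,\qquad \kappa(\bar x)\le b_j\le(B-1)\lambda^{-j}\qquad(x\in X_j). \tag{6.1}$$

### 6.3. Coherent lifts

**Lemma 9.** *After finitely many more relations are added to $R$, there is $B'\ge0$ such that the elements of*
$$\mathcal H=\{h\in G\smallsetminus\{1\}:\ \kappa(h)\le B/\mu(h)+B'\}$$
*have lifts $[h]\in\widehat G$, with $[\bar s]=s$ for $s\in S$, satisfying:*

(a) *$s[h]s^{-1}=[\bar sh\bar s^{-1}]$ whenever $s\in S$ and both $h$ and $\bar sh\bar s^{-1}$ lie in $\mathcal H$;*

(b) *$\Theta[h]=[\theta h]$ whenever $\theta h\in\mathcal H$.*

Note that $\theta h\in\mathcal H$ implies $h\in\mathcal H$. Applying (a) one letter at a time gives, for a word $w$ of length $\ell$,
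$$w[h]w^{-1}=[\bar wh\bar w^{-1}]\quad\text{if}\quad\kappa(h)+2\sigma\ell\le B/\mu(h)+B'. \tag{6.2}$$

*Proof.* **The relations.** Fix an integer $k\ge2(B+1)$. Partition $[0,1)$ into intervals, called *cells*, with endpoints in $\mathbb Z[\lambda]$ and lengths at most $\lambda^3/(2k)$. A *patch* is a union of at most $2k$ cells, so it has measure at most $\lambda^3$.

For each patch choose a word carrying it into $I_1$. Let $\mathcal V$ consist of these words and the empty word.

Consider each of the finitely many pairs $(w,W)$, where $W$ is a patch and $w=v'sv^{-1}$ with $v,v'\in\mathcal V$ and $s\in S\cup\{1\}$. The figure $O_w=I_1\cap\bar w^{-1}I_1$ has measure at least $2\lambda-1=\lambda^3$. Choose a figure $W'$ of measure $\lambda^3$ with
$$W\cap O_w\subset W'\subset O_w.$$
Both $W'$ and $\bar wW'$ lie in $I_1$. So there are words $u_1,u_2$ with
$$\theta(\bar u_1)(W')=I_3,\qquad \theta(\bar u_2)\,\bar w=\theta(\bar u_1)\ \text{ on }W'.$$
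The word $z=\Theta(u_2)\,w\,\Theta(u_1)^{-1}$ acts as the identity on $I_3$. Add to $R$ the commutators of $z$ with the elements of $\Theta^3(S)$. Then $z$ centralizes $\Theta^3(\widehat G)$.

Let $\ell_1$ bound the lengths of all words in $\mathcal V$ and of all the $u_1,u_2$. Put $B'=12\sigma\ell_1$, so that
$$\lambda(B'+2\sigma\ell_1)+2\sigma\ell_1\le B'. \tag{6.3}$$
Choose $\delta>0$ smaller than every cell length and every $\mu(\bar s)$, with $\delta(B'+2\sigma\ell_1)\le1$.

Only finitely many $h\in\mathcal H$ have $\mu(h)\ge\delta$. Choose words lifting them, with $[\bar s]=s$. Add to $R$ all instances of (a) and (b) involving only these elements. This completes the choice of $R$.

**The induction.** Suppose lifts satisfying (a) and (b) are defined for all elements of $\mathcal H$ with $\mu\ge\varepsilon$, where $\varepsilon\le\delta$. We extend them to $\mu\ge\lambda\varepsilon$. Let $h\in\mathcal H$ have $\lambda\varepsilon\le\mu(h)<\varepsilon$.

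For any $v\in\mathcal V$, the element $\bar vh\bar v^{-1}$ has $\kappa\mu\le B+1$. Its support has at most $k$ components, each shorter than any cell, so it lies in a patch.

Call $v$ *suitable* for $h$ if $\bar vh\bar v^{-1}$ is supported in $I_1$. A suitable $v$ exists, since $h$ itself is supported in a patch. For suitable $v$, put $h_v=\theta^{-1}(\bar vh\bar v^{-1})$. Then $\mu(h_v)\ge\varepsilon$, and (6.3) gives
$$\kappa(h_v)+2\sigma\ell_1\le B/\mu(h_v)+B'. \tag{6.4}$$
In particular, $[h_v]$ is already defined.

Suppose $h'=\bar sh\bar s^{-1}\in\mathcal H$ with $s\in S\cup\{1\}$. Let $v$ be suitable for $h$ and $v'$ for $h'$, and put $w=v'sv^{-1}$. We claim that
$$w\,\Theta[h_v]\,w^{-1}=\Theta[h'_{v'}]. \tag{6.5}$$

The corresponding identity holds in $G$, so $\theta(h_v)$ is supported in $O_w$. It is also supported in a patch $W$. Take $u_1,u_2,z$ as chosen for $(w,W)$, and put $f=\bar u_1h_v\bar u_1^{-1}$.

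Then $\theta(f)$ is supported in $I_3$, so it commutes with $\bar z$. This gives $f=\bar u_2h'_{v'}\bar u_2^{-1}$. By (6.4) and the cases of (6.2) already established,
$$u_1[h_v]u_1^{-1}=[f]=u_2[h'_{v'}]u_2^{-1}.$$
Since $f\in\theta^2(G)$, two established instances of (b) give $[f]\in\Theta^2(\widehat G)$. So $z$ commutes with $\Theta[f]$. Substituting $w=\Theta(u_2)^{-1}z\,\Theta(u_1)$ proves (6.5).

Now define $[h]=v^{-1}\,\Theta[h_v]\,v$ for any suitable $v$. By (6.5) with $s=1$, this is independent of $v$. The general case of (6.5) gives (a). Taking $v$ empty when $h\in\theta(G)$ gives (b). Repeating the extension covers all of $\mathcal H$. ∎

**Proof of Proposition 8.** By induction on $j$, using (b), (6.1) and (6.2), every $x\in X_j$ satisfies $x=[\bar x]$ in $\widehat G$.

Let $w$ be a word of length $\ell$ with $\bar w=1$. Choose $j$ with $2\sigma\ell\le\lambda^{-j}$. For $x\in X_j$, (6.1) gives
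$$\kappa(\bar x)+2\sigma\ell\le B\lambda^{-j}\le B/\mu(\bar x).$$
By (6.2), $wxw^{-1}=[\bar w\bar x\bar w^{-1}]=x$. Since $X_j$ generates $\widehat G$, the element $w$ is central. ∎

### 6.4. The presentation

We use the following case of Li's theorem [L, Theorems A and B]. For a minimal Cantor system, there is a connective spectrum $\mathbb K$ whose homology is that of the transformation groupoid, and
$$H_*([[\varphi]])\cong H_*(\Omega_0^\infty\mathbb K).$$
For a Sturmian shift, the groupoid homology is $\mathbb Z^2$ in degree 0, $\mathbb Z$ in degree 1, and zero otherwise. By Serre's finiteness theorems, the homotopy groups of $\mathbb K$ and the homology groups of $\Omega_0^\infty\mathbb K$ are finitely generated. So $H_2(G)$ is finitely generated.

Let $Z$ be the central kernel in Proposition 8. The exact sequence
$$H_2(G)\to Z\to H_1(\widehat G)$$
shows that $Z$ is finitely generated. Add words representing its generators to $R$. Then $G=\langle S\mid\Theta^j(R),\ j\ge0\rangle$, and therefore
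$$E=\langle\,S,t\ \mid\ R,\ \ tst^{-1}=\Theta(s)\ \ (s\in S)\,\rangle.$$
This presentation is finite, which completes the proof of Theorem A. ∎
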